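\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\KK}{\operatorname{K}}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Higher Traces on Foliation $C^*$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The local index theorem for a foliation groupoid $G$ evaluates the index of a
Dirac-type operator against a closed holonomy-invariant transverse current.
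We ask whether this number depends only on the index in $\KK_*(C^*_r(G))$.
If $G$ is Hausdorff then it does, for every current of finite order.
Otherwise the reduced index can lose all information. We construct a minimal
smooth foliation of a closed $3$-manifold on which every leafwise elliptic
operator has reduced index zero, and a spin foliation with the same property on
a manifold with nonzero $\widehat{A}$-genus. In particular, Connes' extension
theorem for the transverse fundamental class does not hold for arbitrary smooth
foliations. It fails in every homotopy class of transversely oriented foliations
of dimension at least three and codimension at least two, for all integrating
groupoids at once.
\end{abstract}

\section{Introduction}

A leafwise elliptic operator has two indices. The first lies in the K-theory of
a smooth convolution algebra, where it can be computed by cyclic cohomology.
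The second lies in the K-theory of the reduced $C^*$-algebra, where it vanishes
if the operator is invertible. Geometric applications of index theory for
foliations depend on carrying a formula for the first index over to the second.
For background we refer to Connes' book \cite[Chapters II and III]{Co94}.

We use the setting of Gorokhovsky and Lott \cite{GL}. Let $G$ be a foliation
groupoid, that is, a Lie groupoid with injective anchor. Let $\rho$ be a closed
holonomy-invariant transverse current of even degree on its space of units $M$.
Let $G$ act freely, properly and cocompactly on a manifold $P$ whose fibers over
$M$ are even-dimensional and equivariantly spin. The quotient $N = P/G$ is a
closed manifold with a foliation $F$. A Hermitian bundle $V$ with connection on
$N$ determines a $G$-invariant fiberwise Dirac-type operator $D$ on $P$. By
\cite[Theorem 1]{GL}, the smooth index of $D$ pairs with $\rho$ to give
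\begin{equation} \label{formula}
\int_{N} \widehat{A}(TF) \, \ch(V) \, \nu^* \omega_\rho .
\end{equation}
Here $\nu : N \rightarrow BG$ is the classifying map and $\omega_\rho$ is the
cohomology class determined by $\rho$. Write $\Ind_r D \in \KK_0(C^*_r(G))$ for
the reduced index. We say that $\rho$ \emph{gives a higher trace} if there is a
homomorphism $\varphi_\rho : \KK_0(C^*_r(G)) \rightarrow \C$ that sends
$\Ind_r D$ to (\ref{formula}) for all $P$ and $V$.

Invariant transverse measures give traces. Connes \cite{Co86} obtained higher
traces from the transverse fundamental class and from the Gelfand--Fuchs
classes. His theorem is often quoted with no separation hypothesis on the
groupoid, and sometimes for all closed invariant currents; see for instance
\cite[Section 3.1 and Example 9]{GL}. We show that the second of these
extensions is correct and that the first is not.

\begin{theorem} \label{thm1}
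If $G$ is Hausdorff then every closed holonomy-invariant transverse current of
even degree and finite order gives a higher trace.
\end{theorem}

The order is automatically finite if $M$ is compact. There is no hypothesis on
the transverse geometry or on the spectrum of $D$. Currents of odd degree are
covered by taking the product with $\R$.

\begin{theorem} \label{thm2}
There is a closed $3$-manifold with a $C^\infty$ transversely oriented
codimension-one foliation $F$, all of whose leaves are dense, for which the
analytic index map
\begin{equation} \label{indexmap}
\Ind_r : \KK^*(T^*F) \longrightarrow \KK_*(C^*_r(\Hol(F)))
\end{equation}
is zero in both degrees.
\end{theorem}

Here $\Hol(F)$ is the holonomy groupoid.

\begin{corollary} \label{cor1}
a. There is a smooth foliation of a closed $4$-manifold whose transverse
fundamental class does not give a higher trace. \\
b. There is a closed spin $12$-manifold $W$ with $\widehat{A}(W) \neq 0$,
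carrying a smooth spin foliation for which (\ref{indexmap}) is zero.
\end{corollary}

One might hope that such foliations are rare, or that the difficulty disappears
on passing to the monodromy groupoid. The next theorem rules out both. The
\emph{class of a point} in $\KK_q(C^*_r(G))$ is the image of the Bott class of a
small transverse $q$-disk. It is the index of a symbol supported in one flowbox,
and the index formula assigns to it the value $\pm 1$ on the transverse
fundamental class.

\begin{theorem} \label{thm3}
Let $F$ be a smooth foliation of a closed connected manifold, of dimension
$p \ge 3$ and codimension $q \ge 2$. Then $TF$ is homotopic to the tangent plane
field of a smooth foliation $F'$ with the following property. For every
foliation groupoid $G$ that integrates $F'$, the class of a point in
$\KK_q(C^*_r(G))$ is zero.
\end{theorem}

Suppose that $F$ is transversely oriented. Then the geometric cycle given by a
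point generates $\HH_0(BG;\Q)$, so the Baum--Connes assembly map is not
rationally injective for any of these groupoids. The vanishing statements in
Theorems \ref{thm2} and \ref{thm3} persist in every quotient of the reduced
algebra, including the essential $C^*$-algebra.

We now discuss earlier work and the methods. The pairing of currents with the
smooth index is studied in \cite{BH04,GL}. Heitsch--Lazarov \cite{HL} and
Benameur--Heitsch \cite{BH08} relate it to the kernel of $D$ under spectral and
regularity assumptions. Antonini, Azzali and Skandalis \cite{AAS} recently
treated transverse measures and the Godbillon--Vey class in KK-theory. The proof
of Theorem \ref{thm1} follows Connes' strategy \cite{Co86} of passing to a bundle
of metrics, on which the holonomy is almost isometric. His estimates concern
currents of order zero, and we know of no proof in the literature for positive
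order. What we add is a representation of the convolution algebra on jets of
differential forms. It controls any fixed number of transverse derivatives, and
it is triangular, so it does not change spectra.

Higson, Lafforgue and Skandalis \cite{HLS} showed that injectivity and
surjectivity of the assembly map can fail for non-Hausdorff holonomy groupoids;
see also Mart\'{\i}nez--Szak\'acs \cite{MS}. The mechanism is that a nonamenable
group of germs, acting trivially on one side of a point, produces an unexpected
projection. We use this idea in Proposition \ref{projection} and do not claim it
as ours. The new steps are the following. For Theorem \ref{thm2} we move the
projection around a minimal circle action and use perfect groups to kill every
index class. For Theorem \ref{thm3} we build the projection from vanishing
cycles, so that it exists in every integrating groupoid, and we insert it into a
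given foliation by Thurston's h-principle.

We do not decide the Baum--Connes conjecture for smooth foliations with Hausdorff
holonomy groupoid, nor whether all currents give higher traces on the full
$C^*$-algebra of a non-Hausdorff groupoid. Our examples also do not contradict
Connes' vanishing theorem for leafwise positive scalar curvature, for which see
Zhang \cite{Zh}. Corollary \ref{cor1}.b shows that this theorem cannot in general
be deduced from the vanishing of the reduced index on the holonomy groupoid.

Section \ref{sec2} fixes notation and recalls the topological index. Section
\ref{sec3} proves Theorem \ref{thm1}. Section \ref{sec4} constructs the
projections. Theorem \ref{thm2} and Corollary \ref{cor1} are proved in Section
\ref{sec5}, and Theorem \ref{thm3} in Section \ref{sec6}.

\section{Currents and Cyclic Cocycles} \label{sec2}

In this section we pass to a complete transversal and write down the cyclic
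cocycle of a current. We then evaluate it on classes that come from \'etale maps.
By the Connes--Skandalis theorem, these account for all indices.

\subsection{\'Etale groupoids}

Let $\Gamma$ be a smooth \'etale groupoid with range and source maps $r, s$. Its
unit manifold $T$ is Hausdorff, but $\Gamma$ need not be. The convolution algebra
$C^\infty_c(\Gamma)$ is spanned by the smooth functions with compact support in
an open bisection, extended by zero. For $x \in T$ put $\Gamma_x = s^{-1}(x)$ and
\begin{equation}
(\lambda_x(a)\xi)(\gamma) = \sum_{\gamma_1\gamma_2 = \gamma}
a(\gamma_1)\,\xi(\gamma_2), \qquad \xi \in \ell^2(\Gamma_x).
\end{equation}
Then $C^*_r(\Gamma)$ is the completion for the norm $\sup_x \|\lambda_x(a)\|$.
A bounded function $f$ on $T$ acts on each $\ell^2(\Gamma_x)$ as multiplication
by $f \circ r$. We write $f \in C^*_r(\Gamma)$ if this family of operators comes
from an element of $C^*_r(\Gamma)$.

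The restriction of a foliation groupoid $G$ to a complete transversal $T$ is an
\'etale groupoid $\Gamma$, which is Hausdorff if $G$ is. The algebras $C^*_r(G)$
and $C^*_r(\Gamma)$ are Morita equivalent, and we identify their K-groups. A
holonomy-invariant transverse current of degree $k$ is a continuous functional
$\rho$ on $\Omega^k_c(T)$ that is invariant under $\Gamma$.

Suppose that $\Gamma$ is Hausdorff. The compactly supported forms
$\Omega^*_c(\Gamma)$ are a differential graded algebra under convolution. Since
$T$ is open and closed in $\Gamma$, restriction to $T$ is a chain map into
$\Omega^*_c(T)$. If $\rho$ is closed and invariant then
$\omega \mapsto \rho(\omega|_T)$ is a closed graded trace. Hence
\begin{equation}
\tau_\rho(a^0, \ldots, a^k) = \rho\big( (a^0\, da^1 \cdots da^k)|_T \big)
\end{equation}
is a cyclic cocycle on $C^\infty_c(\Gamma)$. We normalize the pairing of cyclic
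cocycles with $\KK_0$ so that when $\Gamma = T$, the cocycle $\tau_\rho$ sends
$E$ to $\langle \ch(E), \rho \rangle$.

\subsection{The topological index}

A \emph{$\Gamma$-cocycle} $f$ on a manifold $Z$ consists of a locally finite open
cover $\{U_i\}$, submersions $f_i : U_i \rightarrow T$ and smooth maps
$\gamma_{ij} : U_i \cap U_j \rightarrow \Gamma$, with
$r\gamma_{ij} = f_i$, $s\gamma_{ij} = f_j$ and
$\gamma_{ij}\gamma_{jk} = \gamma_{ik}$. The fibers of the $f_i$ define a
foliation of $Z$. If it is oriented then a partition of unity and integration
along these fibers give a closed current $f^*\rho$ on $Z$.

A cocycle $e$ is \emph{\'etale} if the maps $e_i$ are open embeddings. The
\v{C}ech groupoid of the cover is then an open subgroupoid of the product of
$\Gamma$ with the pair groupoid of the index set. Choose smooth real functions
$\phi_i$, supported in $U_i$, with $\sum_i \phi_i^2 = 1$. For
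$h \in C^\infty_c(Z)$, let $\theta(h)$ be the matrix whose $(i,j)$-entry is
$\phi_i h \phi_j$, placed on the bisection $\gamma_{ij}(U_i \cap U_j)$. Then
$\theta$ is a $*$-homomorphism, and it induces
$e_! : \KK^0_c(Z) \rightarrow \KK_0(C^*_r(\Gamma))$.

\begin{lemma} \label{etale}
If $\Gamma$ is Hausdorff then the pullback of $\tau_\rho \# \tr$ under $\theta$
is the cocycle $\tau_{e^*\rho}$ on $C^\infty_c(Z)$.
\end{lemma}
\begin{proof}
The computation takes place in the \v{C}ech groupoid, so we may treat $\theta(h)$
as the matrix-valued function $h\,uu^t$ on $Z$, where $u$ is the column vector
$(\phi_i)$. We have $u^t u = 1$ and $u^t du = du^t u = du^t \wedge du = 0$. Thus
every term of $\tr(\theta(h^0)\, d\theta(h^1) \cdots d\theta(h^k))$ that contains
$du$ or $du^t$ vanishes. What remains is $h^0\, dh^1 \cdots dh^k$.
\end{proof}

In the setting of the introduction, the principal bundle $P \rightarrow N$ gives
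a $\Gamma$-cocycle $f$ on $N$ whose foliation is $F$. The current $f^*\rho$ is
Poincar\'e dual to $\nu^*\omega_\rho$ \cite[Section 5.2]{GL}. Choose an embedding
$j : N \rightarrow \R^{2n}$. The orthogonal complement of $dj(TF)$ in
$N \times \R^{2n}$ is a spin vector bundle of even rank. Let $Z$ be a small open
disk bundle in it, with Thom class $t \in \KK^0_c(Z)$. After refining the cover,
the maps $(x,v) \mapsto (f_i(x), j(x) + v)$ form an \'etale cocycle $e$ on $Z$
with values in $\Gamma \times \R^{2n}$.

Let $b_n \in \KK^0_c(\R^{2n})$ be the Bott class. The longitudinal index theorem
of Connes and Skandalis \cite{CS}, \cite[Section II.9]{Co94} states that
\begin{equation} \label{CSthm}
\Ind_r D \otimes b_n = e_!(t \cdot V).
\end{equation}
It is usually stated for the holonomy groupoid of $F$. Its proof involves only a
neighborhood of the units, so it applies to the groupoid $(P \times_M P)/G$ and
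hence to $G$. With the usual sign conventions, the formula for the Chern
character of a Thom class gives
\begin{equation} \label{RR}
\big\langle \ch(t \cdot V),\, e^*(\rho \times [\R^{2n}]) \big\rangle
= \big\langle \widehat{A}(TF) \ch(V),\, f^*\rho \big\rangle ,
\end{equation}
which is the number (\ref{formula}).

\section{The Hausdorff Case} \label{sec3}

In this section all groupoids are Hausdorff. We first extend $\tau_\rho$ to a
subalgebra with the correct K-theory, assuming that the action is almost
isometric. We then remove this assumption by means of a bundle of metrics.

\subsection{Jets}

Call $\Gamma$ \emph{almost isometric} if the tangent bundle of $T$ has a
filtration by invariant subbundles whose successive quotients carry invariant
metrics.

\begin{proposition} \label{jets}
Let $\Gamma$ be almost isometric and let $\rho$ be a closed invariant current of
even degree $k$ and order at most $\ell$. There are homomorphisms
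$\psi_n : \KK_0(C^*_r(\Gamma \times \R^{2n})) \rightarrow \C$, for $n \ge 0$,
with the following properties. \\
a. If $e$ is an \'etale cocycle on $Z$ with values in $\Gamma \times \R^{2n}$ and
$E \in \KK^0_c(Z)$ then
$\psi_n(e_! E) = \langle \ch(E), e^*(\rho \times [\R^{2n}]) \rangle$. \\
b. $\psi_n(x \otimes b_n) = \psi_0(x)$ for all $x \in \KK_0(C^*_r(\Gamma))$.
\end{proposition}
\begin{proof}
Let $J$ be the bundle of $\ell$-jets of complex differential forms on $T$. It is
a bundle of algebras on which $\Gamma$ acts. Filter it by order of vanishing. The
quotients are $\operatorname{Sym}^j T^*T \otimes \Lambda^* T^*T \otimes \C$, and
the jet of a function acts on each of them by its value. Using the hypothesis,
refine this to an invariant filtration whose quotients have invariant metrics.
Choose a smooth splitting and give $J$ the direct sum metric.

For $x \in T$, let $H_x$ be the Hilbert sum of the spaces $J_{r(\gamma)}$ over
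$\gamma \in \Gamma_x$. As $r$ is a local diffeomorphism, a form
$\omega \in \Omega^*_c(\Gamma)$ has a jet
$j^\ell\omega(\gamma) \in J_{r(\gamma)}$ at each $\gamma$. Put
\begin{equation}
(\pi_x(\omega)\xi)(\gamma) = \sum_{\gamma_1\gamma_2=\gamma}
j^\ell \omega(\gamma_1) \wedge (\gamma_1)_* \xi(\gamma_2).
\end{equation}
This is a representation of the algebra $\Omega^*_c(\Gamma)$. The norm
$\|\omega\|_J = \sup_x \|\pi_x(\omega)\|$ is finite, as one sees by taking
$\omega$ supported in a bisection. For $a \in C^\infty_c(\Gamma)$ put
\begin{equation}
\varpi_x(a) = \begin{pmatrix} \pi_x(a) & 0 \\ \pi_x(da) & \pi_x(a) \end{pmatrix}.
\end{equation}
By the Leibniz rule, $\varpi_x$ is a homomorphism. Let $B$ be the Banach algebra
completion of $C^\infty_c(\Gamma)$ for the norm
$\|a\|_B = \sup_x \|\varpi_x(a)\|$.

We first compare $B$ with $C^*_r(\Gamma)$. The operator $\varpi_x(a)$ is block
triangular, with a number $m$ of diagonal blocks that does not depend on $a$ or
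$x$. Each diagonal block acts on a sum
$\bigoplus_{\gamma \in \Gamma_x} E_{r(\gamma)}$, where $E$ is one of the
quotients of $J$. The isometries $\gamma_* : E_x \rightarrow E_{r(\gamma)}$
identify that block with $\lambda_x(a) \otimes 1$. Hence there is a contractive
homomorphism $\iota : B \rightarrow C^*_r(\Gamma)$ with dense range. Write
$b \in B$ as the sum of its diagonal and strictly triangular parts. Any product
containing $m$ strictly triangular factors vanishes, so for $n \ge m$,
\begin{equation}
\|b^n\|_B \le \sum_{j < m} \binom{n}{j} \|\iota(b)\|^{n-j}\, (2\|b\|_B)^j .
\end{equation}
Thus the spectral radius of $b$ is at most $\|\iota(b)\|$. The same holds for
matrices over the unitalization $B^+$.

Suppose that $b$ is such a matrix and that $\iota(b)$ is invertible. By density
there is a matrix $c$ over $B^+$ with $\|1 - \iota(bc)\| < 1$ and
$\|1 - \iota(cb)\| < 1$. Then $bc$ and $cb$ are invertible, and so is $b$. A
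morphism of Banach algebras with dense range that reflects invertibility of
matrices induces an isomorphism in K-theory \cite[Appendix A]{Bo}. Therefore
$\KK_0(B) \cong \KK_0(C^*_r(\Gamma))$.

Next we extend $\tau_\rho$. For a compact set $K \subset T$, let $B_K$ be the
closure in $B$ of the functions supported in $r^{-1}(K) \cap s^{-1}(K)$. Then
$B_K B^+ B_K \subset B_K$. The identity
$(1+b)^{-1} = 1 - b + b(1+b)^{-1}b$ shows that $B_K^+$ and its matrix algebras
are closed under holomorphic functional calculus. The same is then true for the
dense subalgebra $\mathcal{B} = \bigcup_K B_K$. Hence
$\KK_0(\mathcal{B}) \cong \KK_0(B)$ \cite[Chapter III, Appendix C]{Co94}.

Let $\xi_x \in H_x$ be the jet of the constant function $1$, placed at the unit
$x$. The $\ell$-jet of $\omega|_T$ at $x$ is the component of
$\pi_x(\omega)\xi_x$ at that unit. Since $\rho$ has order at most $\ell$, it
follows that $|\rho(\omega|_T)| \le C_K \|\omega\|_J$ whenever $\omega|_T$ is
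supported in $K$. Consequently
\begin{equation}
|\tau_\rho(a^0, \ldots, a^k)| \le C_K\, \|a^0\|_B \cdots \|a^k\|_B
\end{equation}
for functions $a^i$ supported in $r^{-1}(K) \cap s^{-1}(K)$. So $\tau_\rho$
extends by continuity to each $B_K$, and gives a cyclic cocycle on $\mathcal{B}$.
Define $\psi_0$ to be its pairing with
$\KK_0(\mathcal{B}) \cong \KK_0(C^*_r(\Gamma))$. Define $\psi_n$ in the same way,
starting from $\Gamma \times \R^{2n}$ and $\rho \times [\R^{2n}]$. Part (a)
follows from Lemma \ref{etale}.

For part (b), note that the jet bundle of $T \times \R^{2n}$ is an equivariant
direct sum of quotients of $J$, indexed by the monomials $y^\alpha dy^I$ in the
coordinates of $\R^{2n}$. We use the sum of the quotient metrics on it. For a
fixed $g \in C^\infty_c(\R^{2n})$, the norm of $a \otimes g$ is then at most
$C_g \|a\|_B$. Hence the algebraic tensor product
$\mathcal{B} \otimes C^\infty_c(\R^{2n})$ maps to the algebra used to define
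$\psi_n$. On this tensor product the cocycle is
$\tau_\rho \# \tau_{[\R^{2n}]}$; this is true for smooth elements and extends by
continuity. Part (b) now follows from the multiplicativity of the pairing under
cup products \cite[Sections III.1 and III.3]{Co94}.
\end{proof}

\subsection{The bundle of metrics}

Now let $\Gamma$ be any Hausdorff \'etale groupoid. Let $\pi : X \rightarrow T$
be the bundle whose fiber over $x$ is the set of pairs $(g_1, g_2)$ of inner
products on $T_xT$. The fibers are simply connected symmetric spaces of
nonpositive curvature, and $\Gamma$ maps them isometrically to one another. Let
$Q$ be the vertical tangent bundle. Parallel transport along the geodesic from
$g_1$ to $g_2$ identifies the two summands of $Q$, so $Q$ has an invariant
Hermitian structure. The quotient $TX/Q = \pi^* TT$ has the invariant metric
$g_1$. Thus the \'etale groupoid $\Gamma_X = \Gamma \ltimes X$ is almost
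isometric.

An \'etale cocycle $e$ on $Z$ with values in $\Gamma \times \R^{2n}$ has an
associated bundle $\pi : Z_X \rightarrow Z$. It lifts to an \'etale cocycle $e_X$
on $Z_X$ with values in $\Gamma_X \times \R^{2n}$.

\begin{lemma} \label{thom}
There is a class
$\kappa \in \operatorname{KK}^\Gamma(C_0(T), C_0(X)) \otimes \Q$ such that for
every $n$, every such $e$ and every $E \in \KK^0_c(Z)$,
\begin{equation} \label{kappa}
\kappa_*(e_! E) = (e_X)_!(E \cdot e^*\kappa)
\qquad \text{and} \qquad
\pi_* \ch(E \cdot e^*\kappa) = \ch(E).
\end{equation}
Here $\kappa_*$ is induced by descent to reduced crossed products, and $\pi_*$ is
integration along the fibers.
\end{lemma}
\begin{proof}
We use Kasparov's dual Dirac element \cite{Ka}, in the groupoid-equivariant
theory of Le Gall \cite{LG}. Choose a section $\sigma$ of $X \rightarrow T$ and
put $v(y) = -\exp_y^{-1}(\sigma(\pi(y))) \in Q_y$. Let $\beta$ be the class of
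Clifford multiplication by $v/(1+|v|^2)^{1/2}$ on $C_0(X; \Lambda^*_\C Q)$. By
nonpositive curvature, replacing $\sigma$ by $\sigma'$ changes $v$ by at most
$d(\sigma,\sigma')$. Hence the operator is $\Gamma$-invariant modulo functions
that vanish at infinity along the fibers, and
$\beta \in \operatorname{KK}^\Gamma(C_0(T), C_0(X))$.

The pullback $e^*\beta$ is a Thom class of $Z_X \rightarrow Z$. So the fiber
integral of its Chern character is $u(Q)$, where $u$ is a universal rational
power series in the Chern classes with constant term $\pm 1$. The Chern character
maps the rational representation ring of the unitary group onto each truncation
of the ring of such power series. We can therefore choose a rational combination
$S$ of Hermitian bundles associated to $Q$ for which $\ch(S)\,u(Q) - 1$ contains
only terms of degree greater than $2\dim X$. These terms vanish on $Z_X$ by
Bott's vanishing theorem \cite{Bt}, because $Q$ is flat along a foliation of
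$Z_X$ of codimension $\dim X$.

Put $\kappa = \beta \otimes S$. Then the second equation in (\ref{kappa}) holds.
The first holds because $e_!$ is the composite of a Morita equivalence and the
inclusion of an open subgroupoid, and descent is compatible with both.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

The current $\rho_X = \rho \circ \pi_*$ on $X$ is closed and invariant, and has
even degree and finite order. Let $\psi_n$ be the homomorphisms that Proposition
\ref{jets} associates to $\Gamma_X$ and $\rho_X$. Put
$\varphi_\rho = \psi_0 \circ \kappa_*$. By Proposition \ref{jets}, equation
(\ref{CSthm}) and Lemma \ref{thom},
\begin{align}
\varphi_\rho(\Ind_r D)
&= \psi_n\big(\kappa_*(\Ind_r D \otimes b_n)\big)
 = \psi_n\big((e_X)_!(t \cdot V \cdot e^*\kappa)\big) \\
&= \big\langle \ch(t \cdot V \cdot e^*\kappa),\,
   e_X^*(\rho_X \times [\R^{2n}]) \big\rangle \notag \\
&= \big\langle \ch(t \cdot V),\, e^*(\rho \times [\R^{2n}]) \big\rangle . \notag
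\end{align}
By (\ref{RR}), this is (\ref{formula}). \qed

\medskip
\noindent
{\bf Example 1 : } Let $F$ be an even-dimensional spin foliation of a closed
manifold, whose holonomy groupoid or monodromy groupoid is Hausdorff. Suppose
that the leafwise Dirac operator twisted by $V$ is uniformly invertible on the
corresponding covers of the leaves. Then the Haefliger class
$\int_F \widehat{A}(TF)\ch(V)$ is annihilated by every closed invariant current.

\section{Projections from One-Sided Holonomy} \label{sec4}

From now on groupoids are allowed to be non-Hausdorff. In this section we
construct pairs of diffeomorphisms that generate a free group near every point of
a closed ball and are trivial outside it. Following the idea of \cite{HLS}, we
show that such a pair puts the characteristic function of the ball into the
reduced $C^*$-algebra.

\subsection{Free pairs}

Let $B \subset \R^q$ be a closed ball, with $q \ge 1$. Let $\mathcal{D}$ be the
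group of $C^\infty$ diffeomorphisms of $\R^q$ that are the identity outside $B$.
Call $(a,b) \in \mathcal{D}^2$ a \emph{free pair} if for every nontrivial word
$w$ in the free group $\FF_2$, the germ of $w(a,b)$ at each point of $B$ is
nontrivial. The following argument is a standard one; compare
\cite[Section 4]{Gh}.

\begin{lemma} \label{free}
Free pairs are dense in $\mathcal{D}^2$ for the $C^\infty$ topology. If $q \ge 2$
then there are also free pairs that preserve volume.
\end{lemma}
\begin{proof}
Fix a point $x_0$ in the interior of $B$ and a reduced word
$w = s_n \cdots s_1$. Put $x_j = s_j(x_{j-1})$. The set of pairs for which
$x_0, \ldots, x_n$ are distinct is open. We show by induction on $n$ that it is
dense.

We may assume that $x_0, \ldots, x_{n-1}$ are distinct and, by symmetry, that
$s_n = a$. Suppose that $x_n$ is one of the earlier points. Choose
$\psi \in \mathcal{D}$ close to the identity that moves $x_{n-1}$ and is
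supported in a neighborhood of $x_{n-1}$ containing none of
$x_0, \ldots, x_{n-2}$. Replace $a$ by $a\psi$. Since $s_{n-1} \neq a^{-1}$, the
points $x_0, \ldots, x_{n-1}$ do not change. The point $x_n$ moves slightly, and
so becomes distinct from them.

Now let $w$ run over all nontrivial words and $x_0$ over a countable dense subset
of the interior of $B$. By Baire's theorem there is a dense set of pairs for
which $w(a,b)$ moves $x_0$ for all such $w$ and $x_0$. These pairs are free. If
$q \ge 2$ then $\psi$ can be chosen to preserve volume, and the argument applies
in the closed subgroup of volume-preserving elements.
\end{proof}

A free pair that is $C^1$-close to the identity is isotopic to the identity in
$\mathcal{D}^2$, by linear interpolation.

\subsection{Blocks}

\begin{definition}
A \emph{block} in an \'etale groupoid $\Gamma$ consists of an open set
$U \subset T$, a closed coordinate ball $B \subset U$, and two open bisections
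$a, b$ with source and range $U$, such that \\
1. over $U - B$, both $a$ and $b$ consist of units, and \\
2. the diffeomorphisms of $U$ induced by $a$ and $b$ form a free pair for $B$.
\end{definition}

\begin{proposition} \label{projection}
If $\Gamma$ has a block then the characteristic function $1_B$ belongs to
$C^*_r(\Gamma)$. Moreover, the map
$\KK_*(C_0(\operatorname{int} B)) \rightarrow \KK_*(C^*_r(\Gamma))$ is zero.
\end{proposition}
\begin{proof}
Extend $a$ and $b$ by units to bisections over all of $T$. Left multiplication by
them defines an action of $\FF_2$ on each $\Gamma_x$. An arrow with range outside
$B$ is fixed, by condition 1. The action on the arrows with range in $B$ is free,
by condition 2.

Choose a real function $\chi \in C^\infty_c(U)$ that equals $1$ near $B$. Let
$\chi a$ denote the function $\chi \circ r$ on the bisection $a$, and similarly
for the other generators. Put
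\begin{equation}
\Delta = \chi - \tfrac14 \left( \chi a + \chi a^{-1} + \chi b + \chi b^{-1}
\right) \in C^\infty_c(\Gamma).
\end{equation}
The operator $\lambda_x(\Delta)$ vanishes on the span of the arrows with range
outside $B$. On the span of the other arrows it is a direct sum of copies of the
Laplacian of $\FF_2$. By Kesten's theorem \cite{Ke}, this Laplacian has spectrum
$[1 - \sqrt{3}/2,\, 1 + \sqrt{3}/2]$. Let $g$ be a continuous function that
vanishes at $0$ and equals $1$ on this interval. Then $g(\Delta) = 1_B$.

It follows that the inclusion of $C_0(\operatorname{int} B)$ into $C^*_r(\Gamma)$
factors through $C(B)$. Evaluation at a boundary point of $B$ is an isomorphism
on $\KK_*(C(B))$, and it annihilates $C_0(\operatorname{int} B)$. This gives the
second assertion.
\end{proof}

\noindent
{\bf Remark : } One can see which step of Section \ref{sec3} breaks down. Take
$q = 1$, and let $f$ be a function supported near the left endpoint $x_0$ of $B$.
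The restriction of the form $d(fa)$ to the units is $1_{U-B}\, df$. Its integral
is $f(x_0)$, so integration over the units is not a closed trace.

\medskip
\noindent
{\bf Example 2 : } Give $S^2$ an area form of total area $1$. Let $B$ be a round
disk of irrational area $\vartheta$ and take an area-preserving free pair for
$B$. Suspend it over a surface of genus two, using a surjection of the surface
group onto $\FF_2$. This gives a foliated $S^2$-bundle $N$ with a closed
transverse area form $\omega$. A point outside $B$ gives a section which is a
leaf. The fiber and this section generate $\HH_2(N;\Z)$, so $[\omega]$ is
integral. Hence every measured index $\int_N c_1(V) \wedge \omega$ is an integer.
However, the projection $1_B$ has trace $\vartheta$.

\section{A Foliation with Vanishing Index} \label{sec5}

In this section we prove Theorem \ref{thm2} and Corollary \ref{cor1}. We first
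factor the index map of a suspension through a crossed product. We then construct
a group of circle diffeomorphisms for which the K-theory of the circle dies in
the groupoid algebra. Finally we choose the suspension so that nothing else
contributes.

\subsection{Factorization of the index}

Let a discrete group $\Pi$ act on a closed manifold $T$, and let $\Gamma$ be the
groupoid of germs of the action. Crossed products in this section are full
crossed products. There is a natural homomorphism
$C(T) \rtimes \Pi \rightarrow C^*_r(\Gamma)$.

\begin{lemma} \label{factor}
Let $P \rightarrow T$ be a $\Pi$-equivariant fiber bundle with connected fibers,
where $\Pi$ acts freely, properly and cocompactly on $P$. Let $F$ be the induced
foliation of $P/\Pi$. Then $\Hol(F)$ is Morita equivalent to $\Gamma$, and the
index map (\ref{indexmap}) factors through
$\KK_*(C(T) \rtimes \Pi) \rightarrow \KK_*(C^*_r(\Gamma))$.
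\end{lemma}
\begin{proof}
The groupoid $G' = (P \times_T P)/\Pi$ integrates $F$ and has connected source
fibers. It is Morita equivalent to the action groupoid $T \rtimes \Pi$. The
holonomy groupoid is obtained from $G'$ by identifying arrows with the same germ,
so it is Morita equivalent to $\Gamma$.

The quotient map $G' \rightarrow \Hol(F)$ is \'etale. Summation along its fibers
gives a homomorphism from the full $C^*$-algebra of $G'$ to $C^*_r(\Hol(F))$.
Under the Morita equivalences this is the natural map above. It sends index to
index, because an operator with a given elliptic symbol and its parametrix can
both be chosen with support arbitrarily close to the units.
\end{proof}

\subsection{The group}

If $H$ is a group of orientation-preserving diffeomorphisms of $S^1 = \R/\Z$, let
$\widetilde{H}$ be the group of all lifts of its elements to $\R$. It contains
the unit translation.

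Let $\Lambda \subset \mathrm{PSL}_2(\R)$ be the $(2,3,7)$ triangle group, acting
on the boundary circle. All of its orbits are dense. By \cite{Mi},
\begin{equation}
\widetilde{\Lambda} = \langle x, y, z \mid x^2 = y^3 = z^7 = xyz \rangle .
\end{equation}
In the abelianization these relations give $x = y + z$, then $y = 2z$, and then
$6z = 7z$. So $\widetilde{\Lambda}$ is perfect.

Choose a closed interval $I \subset S^1$ and an element $\lambda \in \Lambda$
with $\lambda I \cap I = \emptyset$. Let $(\phi_1, \phi_2)$ be a free pair for
$I$. Put
\begin{equation}
H = \langle \Lambda,\ \phi_1 \Lambda \phi_1^{-1},\
\phi_2 \Lambda \phi_2^{-1} \rangle .
\end{equation}
This group is finitely generated and acts minimally. The group $\widetilde{H}$ is
generated by three perfect subgroups, so $\widetilde{H}$ and $H$ are perfect. Let
$\Gamma$ be the groupoid of germs of $H$ and put $A = C^*_r(\Gamma)$. Each
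$h \in H$ gives a unitary in $A$, which implements the action of $h$ on functions
on $S^1$.

\begin{lemma} \label{circle}
The map $\KK_*(C(S^1)) \rightarrow \KK_*(A)$ is zero.
\end{lemma}
\begin{proof}
The element $\phi_i \lambda \phi_i^{-1} \lambda^{-1}$ belongs to $H$. It agrees
with $\phi_i$ near $I$, because $\lambda \phi_i^{-1} \lambda^{-1}$ is supported
in $\lambda I$. Hence $\Gamma$ has a block with $B = I$. By Proposition
\ref{projection} we have $1_I \in A$, and the generator of $\KK_1(C(S^1))$ maps
to zero. It remains to show that $[1] = 0$ in $\KK_0(A)$.

Let $x_0$ be the left endpoint of $I$. Let $\mathcal{C}$ be the algebra of
right-continuous functions on $S^1$ that are continuous except for finitely many
jumps at points of the orbit $Hx_0$. Multiplying $1_I$ by a suitable continuous
function gives an element of $\mathcal{C} \cap A$ whose only jump is at $x_0$.
Its translates under $H$, together with $C(S^1)$, span $\mathcal{C}$. Thus
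$\mathcal{C} \subset A$. In particular, an integer-valued function
$n \in \mathcal{C}$ has a class $[n] \in \KK_0(A)$. This class is additive in $n$
and is unchanged when $n$ is translated by an element of $H$.

Fix a lift $\tilde{x}_0 \in \R$ of $x_0$. For $\tilde{h} \in \widetilde{H}$, the
function $1_{[\tilde{x}_0, \infty)} - 1_{[\tilde{h}\tilde{x}_0, \infty)}$ has
compact support. Summing it over the fibers of $\R \rightarrow S^1$ gives an
integer-valued function $n(\tilde{h}) \in \mathcal{C}$. These functions satisfy
\begin{equation}
n(\tilde{g}\tilde{h}) = n(\tilde{g}) + n(\tilde{h}) \circ g^{-1}.
\end{equation}
So $\tilde{h} \mapsto [n(\tilde{h})]$ is a homomorphism from $\widetilde{H}$ to
$\KK_0(A)$. It vanishes because $\widetilde{H}$ is perfect. Its value on the unit
translation is $[1]$.
\end{proof}

\begin{lemma} \label{freegroup}
There are a finitely generated free group $\FF'$ and a surjection
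$\FF' \rightarrow H$ for which the map
$\KK_*(C(S^1) \rtimes \FF') \rightarrow \KK_*(A)$ is zero.
\end{lemma}
\begin{proof}
Choose a finitely generated free group $\FF$ that surjects onto $H$. Since $H$ is
perfect, finitely many elements of $[\FF,\FF]$ map to a generating set of $H$.
They define a homomorphism $\alpha : \FF' \rightarrow \FF$ from a finitely
generated free group. The composite $\FF' \rightarrow H$ is onto, and $\alpha$ is
zero on abelianizations.

Put $C = C(S^1)$. Both free groups act trivially on $\KK_*(C)$. By
Pimsner--Voiculescu \cite{PV} and Cuntz \cite{Cu}, there is an exact sequence
\begin{equation}
0 \rightarrow \KK_*(C) \rightarrow \KK_*(C \rtimes \FF) \rightarrow
\HH_1(\FF;\Z) \otimes \KK_{*-1}(C) \rightarrow 0,
\end{equation}
and similarly for $\FF'$. Under the assembly isomorphism, this is the sequence
given by the skeleta of the graph $B\FF$. It is natural with respect to $\alpha$,
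because assembly into full crossed products is natural for group homomorphisms.
Since $\alpha$ induces zero on the right-hand terms, it maps
$\KK_*(C \rtimes \FF')$ into the image of $\KK_*(C)$. By Lemma \ref{circle}, that
image maps to zero in $\KK_*(A)$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm2} and Corollary \ref{cor1}}

Let $\Sigma$ be a closed oriented surface whose genus is the rank of $\FF'$. Its
fundamental group $\Pi$ surjects onto $\FF'$, and hence acts on $S^1$ through
$H$. Put $M = (\widetilde{\Sigma} \times S^1)/\Pi$, with the suspension
foliation. This foliation is smooth and transversely oriented. Its leaves are
dense because $H$ acts minimally. The map $C(S^1) \rtimes \Pi \rightarrow A$
factors through $C(S^1) \rtimes \FF'$, so it is zero in K-theory by Lemma
\ref{freegroup}. Theorem \ref{thm2} now follows from Lemma \ref{factor}.

For the corollary, let $\Pi$ act on $T = S^1 \times S^1$ through the first
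factor. The crossed product and the groupoid algebra are both tensored with
$C(S^1)$, so the map between their K-groups is still zero. By Lemma \ref{factor},
the index map vanishes for every $P \rightarrow T$ as in that lemma.

First take $P = \widetilde{\Sigma} \times T$. The quotient is
$N = M \times S^1$, with a two-dimensional foliation $F$. The bundle $TF$ is
pulled back from $\Sigma$, so it is spin and $\widehat{A}(TF) = 1$. Let
$c : N \rightarrow S^4$ be a map of degree one, and let $V$ be the pullback of a
bundle on $S^4$ with nonzero second Chern number. If $\rho$ is the transverse
fundamental class then (\ref{formula}) equals $\int_N \ch(V) \neq 0$, whereas
$\Ind_r D = 0$. This is part (a).

For part (b), Krannich, Kupers and Randal-Williams \cite{KKR} construct a smooth
oriented bundle $\mathbb{H}P^2 \rightarrow E \rightarrow S^4$ with
$\widehat{A}(E) \neq 0$. Its vertical tangent bundle is spin, since $E$ is
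$3$-connected. Put $W = c^*E$, and foliate $W$ by the inverse images of the
leaves of $N$. The manifolds $N$ and $S^4$ are stably parallelizable. Hence $W$
is spin and $\widehat{A}(W) = \widehat{A}(E) \neq 0$. The tangent bundle of the
foliation is the sum of $TF$ and the vertical bundle, so it is spin as well.
Finally, Lemma \ref{factor} applies with $P$ equal to the pullback of $W$ to
$\widetilde{\Sigma} \times T$. \qed

\section{Vanishing Cycles} \label{sec6}

In this section we prove Theorem \ref{thm3}. To get a block in the monodromy
groupoid, we need two loops that have free holonomy on a closed ball $B$ and are
null-homotopic in the leaves outside $B$. We build a local model with this
property and then extend it to the whole manifold.

\subsection{The local model}

Let $B$ be the closed unit ball in $\R^q$. Let $(a,b)$ be a free pair for $B$
that is isotopic to the identity in $\mathcal{D}^2$. Let $Y$ be a smooth radial
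vector field on $\R^q$ that points outward for $1 < |x| < 2$ and vanishes
elsewhere.

In $\R^3$, fix an axis and an open half-plane bounded by it. Let $\theta$ be the
angular $1$-form about the axis, with period $1$. In the half-plane, take two
closed disks $D_1$ and $D_2$ that meet in a single point $v$. Put
$R = \partial D_1 \cup \partial D_2$. Let $C \cong R \times S^1$ be obtained by
rotating $R$ about the axis, and put $C' = C \cup D_1 \cup D_2$.

Let $N_0$ be a neighborhood of $R$ in the half-plane that is an open pair of
pants. Choose two disjoint proper arcs in $N_0$, with the $i$-th arc crossing
$\partial D_i$ once and missing the other circle. Across collars of these arcs,
insert the isotopies from the identity to $a$ and to $b$. This gives a flat
connection form $A_0$ on $N_0 \times \R^q$, with values in vector fields
supported in $B$. Its holonomies around $\partial D_1$ and $\partial D_2$ are $a$
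and $b$.

Pull $A_0$ back to the set $N_1$ obtained by rotating $N_0$. Let $N_2$ be the
complement of the axis. Vector fields supported in $B$ commute with $Y$, and they
vanish for $|x| > 1$. Therefore the equation
\begin{equation}
dx = A_0 + \theta \otimes Y
\end{equation}
defines a foliation $F_1$ on the open set
$(N_1 \times \R^q) \cup (N_2 \times \{|x| > 1\})$. It is transverse to the
$\R^q$-factors. If $p > 3$, we take the product with $\R^{p-3}$ in the leaf
direction. Then $F_1$ is defined near the compact set
\begin{equation}
K = \big(C \times \{|x| \le 3\}\big) \cup
\big(C' \times \{3/2 \le |x| \le 3\}\big) \subset \R^p \times \R^q .
\end{equation}

\begin{lemma} \label{model}
Let $F'$ be a foliation that agrees with $F_1$ near $K$, and let $G$ be a
foliation groupoid that integrates $F'$. Then the restriction of $G$ to a
complete transversal containing $U = \{v\} \times \{|x| < 3\}$ has a block.
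\end{lemma}
\begin{proof}
Lift the loop $\partial D_i$ to a leafwise path that starts at $(v,x) \in U$.
These paths stay in $K$. They define two bisections of the monodromy groupoid
over $U$, with holonomies $a$ and $b$. There is a morphism from the monodromy
groupoid to $G$ that is the identity on units and is compatible with holonomy
\cite[Proposition 1]{CM}. We obtain two bisections of $G$ that satisfy condition
2 in the definition of a block.

For condition 1, it suffices to show that if $1 < |x| < 3$ then the lifted path,
which is the loop $\partial D_i \times \{x\}$, is null-homotopic in its leaf. If
$|x| \ge 3/2$ then it bounds the disk $D_i \times \{x\}$. This disk lies in $K$,
and it lies in a leaf because $\theta$ vanishes on the half-plane.

Suppose that $1 < |x| < 3/2$. Rotate the loop about the axis through the angle
$2\pi s$, while moving $x$ along the flow of $Y$ for time $s$. This is a free
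homotopy inside the leaf and inside $K$. After sufficiently many full turns it
ends at a loop $\partial D_i \times \{x'\}$ with $3/2 \le |x'| < 2$, to which the
previous case applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

We use two theorems of Thurston. The first says that the classifying space
$B\overline{\Gamma}_q$ of smooth codimension-$q$ Haefliger structures with
trivialized normal bundle is $(q+1)$-connected \cite{Th1}. For the second
\cite{Th2}, let $\tau$ be a plane field of codimension $q \ge 2$ on a manifold
$M$. Suppose that $TM/\tau$ is the normal bundle of a Haefliger structure which,
near a closed set $K$, is a foliation tangent to $\tau$ with its natural normal
bundle. Then $\tau$ is homotopic, relative to a neighborhood of $K$, to the
tangent field of a foliation.

Let $(M,F)$ be as in Theorem \ref{thm3}. Identify a flowbox with
$\R^p \times \R^q$, so that $F$ and $F_1$ are both defined near $K$. Both are
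transverse to the $\R^q$-factors, and this trivializes their normal bundles. Let
$\tau$ be a plane field that equals $TF_1$ near $K$, equals $TF$ outside the
flowbox, and is transverse to the $\R^q$-factors inside it. Such a field exists
by convexity, and it is homotopic to $TF$.

The set $C \times \{|x| \le 3\}$ has the homotopy type of a $2$-complex. Up to
homotopy, $K$ is obtained from it by attaching the sets $D_i \times S^{q-1}$
along $\partial D_i \times S^{q-1}$. Thus $K$ has the homotopy type of a complex
of dimension $q+1$. By the first theorem, $F$ and $F_1$ define homotopic maps
from a regular neighborhood of $K$ to $B\overline{\Gamma}_q$. By homotopy
extension, $M$ has a Haefliger structure with normal bundle $TM/\tau$ that equals
$F_1$ near $K$. By the second theorem, $\tau$ is homotopic to the tangent field
of a smooth foliation $F'$ that equals $F_1$ near $K$.

Let $G$ be any foliation groupoid that integrates $F'$. By Lemma \ref{model} and
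Proposition \ref{projection}, the Bott class of the transverse disk
$\operatorname{int} B$ vanishes in $\KK_q(C^*_r(G))$. This is the class of a
point. \qed

\end{document}
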